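\documentclass[english,a4paper,12pt]{amsart}
\usepackage[a4paper,lmargin=2cm,rmargin=2cm,tmargin=4cm,bmargin=4cm]{geometry}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\begin{document}
\title{The space $\ell_\infty$ does not embed uniformly into any Asplund Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
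We prove that a Banach space contains a linear copy of $\ell_1$ as soon as it contains a uniformly homeomorphic copy of the unit ball of $\ell_\infty$, or a coarse Lipschitz copy of $\ell_\infty$. In particular, $\ell_\infty$ has no bi-Lipschitz embedding into an Asplund space, however large the distortion. It also follows that $\ell_\infty$ embeds neither uniformly nor coarsely into any $c_0(\Gamma)$. The same argument shows that, for every infinite cardinal $\kappa$, some metric space embeds uniformly only into Banach spaces containing $\ell_1(\kappa)$. No additional set-theoretic axiom is used.
\end{abstract}
\maketitle

\section{Introduction}
A Banach space is \emph{Asplund} if its separable subspaces have separable duals. Although this is a strong linear restriction, it is almost invisible to separable metric spaces: by Aharoni's theorem~\cite{Aharoni} each of them embeds bi-Lipschitz into $c_0$, and Kalton and Lancien~\cite{KL} obtained distortion $2$. Motivated by a question of Baudier~\cite{Baudier}, Proch\'azka and S\'anchez-Gonz\'alez~\cite{PS} constructed a countable graph whose embeddings with distortion less than $2$ force the target to contain $\ell_1$. So $2$ is the best constant for Asplund targets, and no separable metric space can give a larger one.

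For nonseparable metric spaces, the targets studied so far are mainly the Asplund spaces $c_0(\Gamma)$. Pelant~\cite{Pelant} showed that a metric space embeds uniformly into some $c_0(\Gamma)$ exactly when it has the \emph{uniform Stone property}, that is, when each uniform cover has a point-finite uniform refinement. This property fails for $C([0,\omega_1])$~\cite{PHK}, for $\ell_p(\Lambda)$ with $\Lambda$ large~\cite{PR}, and for all spaces of finite cotype and large density~\cite{HS}; see also~\cite{Swift,HJS}. These results do not rule out other Asplund targets, since $C([0,\omega_1])$ and $\ell_2(\Lambda)$ are themselves Asplund. They apply to $\ell_\infty$ when the continuum is large enough, because $\ell_\infty$ contains $\ell_2(\mathfrak c)$. As far as we know, it has remained open in ZFC whether $\ell_\infty$ embeds uniformly into some $c_0(\Gamma)$, and no metric space was known to admit no bi-Lipschitz embedding into any Asplund space.

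Here we settle both questions by showing that, for $\ell_\infty$, the conclusion of~\cite{PS} holds with no restriction on the distortion. If $X$ does not contain $\ell_1$, then every uniformly continuous map $f:B_{\ell_\infty}\to X$ satisfies
\[
 \inf\set{\norm{f(x)-f(y)}: x,y\in B_{\ell_\infty},\ \norm{x-y}=2}=0 .
\]
This follows from a quantitative statement about the graphs $\set{0,\dots,k}^{\N}\subset\ell_\infty$: their distortion in $X$ is at least of order $\sqrt k$.

The proof has a linear part and a combinatorial part. The linear part starts from the idea of~\cite{PS} that independent patterns in a metric space produce $\ell_1$. We attach to each point a sequence of nearby points. In the absence of $\ell_1$, two disjoint rational averages of their images almost coincide, and the coefficients of these averages define a countable colouring. The combinatorial part finds a long monochromatic path along which these coincidences telescope. The use of interlacing chains in an uncountable set to defeat a countable colouring goes back to Pelant (see~\cite{PR,PHK}) and to Kalton~\cite{Kalton11}. Our chains consist of sets that are small in each of a sequence of finite blocks, like the slaloms of~\cite{BJ}. The path is produced by a game in which information is made to travel slowly inside one block, whose index is the colour itself. In the Appendix we treat larger cardinals and show that the conclusion is close to optimal.

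For coarse embeddings that are not uniformly continuous, our result is complete for the targets $c_0(\Gamma)$. For general Asplund targets we only bound the compression by $O(\sqrt t)$.

\begin{prob}
Does $\ell_\infty$ embed coarsely into some Asplund space? If $B_{\ell_\infty}$ embeds uniformly into $X$, must $X$ contain $\ell_1(\mathfrak c)$?
\end{prob}

Recent work on separable spaces points in the opposite direction. A space without $c_0$ can contain every separable metric space bi-Lipschitz~\cite{OAI}, and $c_0$ embeds coarse Lipschitz into a separable dual~\cite{Sari}.

Banach spaces are real, $B_X$ is the closed unit ball of $X$, and ``$X$ contains $Y$'' refers to a linear isomorphic copy. For a map $f$ from a metric space $(M,d)$ into a Banach space we put
\[
 \omega_f(t)=\sup\set{\norm{f(x)-f(y)}:d(x,y)\le t},\qquad
 \rho_f(t)=\inf\set{\norm{f(x)-f(y)}:d(x,y)\ge t}.
\]
The map is a \emph{uniform embedding} if $\omega_f(t)\to0$ as $t\to0$ and $\rho_f(t)>0$ for all $t>0$. It is a \emph{coarse embedding} if $\omega_f$ is finite and $\rho_f(t)\to\infty$ as $t\to\infty$. A coarse embedding of a normed space is \emph{coarse Lipschitz} if $\liminf_{t\to\infty}\rho_f(t)/t>0$. The \emph{distortion} of an injective $f$ is the product of the Lipschitz constants of $f$ and $f^{-1}$. We refer to~\cite{DGZ} for Asplund spaces. They do not contain $\ell_1$, and $C(K)$ is Asplund precisely when $K$ is scattered.

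\section{Results}
Let $M_k=\set{0,1,\dots,k}^{\N}$, with the metric inherited from $\ell_\infty$. Fix an even integer $m\ge2$ and an integer $a\ge1$, and let $k=ma$. For each integer $j$ and each $t\in\set{0,\dots,k}$ put
\[
 L_j=\set{l\in\set{0,\dots,k-1}:\lfloor l/a\rfloor\equiv j \pmod 2},\qquad
 \varphi_j(t)=2\abs{L_j\cap[0,t)} .
\]
These objects depend only on the parity of $j$. The sets $L_0$ and $L_1$ partition $\set{0,\dots,k-1}$ into alternating intervals of length $a$, so $\varphi_0$ and $\varphi_1$ are staircases, each flat where the other rises. Since $m$ is even, they map $\set{0,\dots,k}$ into itself. Moreover,
\begin{equation}\label{e:stairs}
 \abs{\varphi_j(t)-t}\le a,\qquad \abs{\varphi_j(s)-\varphi_j(t)}\le2\abs{s-t}.
\end{equation}

\begin{lem}\label{l:path}
There is a partition of $\N$ into finite sets $\Gamma_1,\Gamma_2,\dots$ with the following property. For every map $c:M_k\to\N$ there are $n\in\N$ and $x_0,\dots,x_m\in M_k$ such that
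\begin{enumerate}
\item[(a)] $c(x_j)=n$ for $0\le j\le m$;
\item[(b)] $\abs{x_j(\gamma)-x_{j-1}(\gamma)}\le1$ for $1\le j\le m$ and $\gamma\notin\Gamma_n$;
\item[(c)] $\abs{\varphi_j(x_j(\gamma))-\varphi_j(x_{j-1}(\gamma))}\le2$ for $1\le j\le m$ and $\gamma\in\Gamma_n$;
\item[(d)] $\norm{x_0-x_m}=k$.
\end{enumerate}
\end{lem}

\begin{proof}
We write $\Gamma_{<n}$, $\Gamma_{\ge n}$ and $\Gamma_{>n}$ for the corresponding unions of blocks. The blocks are consecutive intervals whose sizes are chosen recursively. Once $\Gamma_{<n}$ is known, let $p_n$ be the number of pairs $(\nu,\pi)$ with $\nu\le n$ and $\pi:\Gamma_{<\nu}\to\set{0,\dots,k}$. Put $s_{n,-1}=0$ and, for $l=0,\dots,k-1$,
\begin{equation}\label{e:sizes}
 d_{n,l}=1+(m+1)\bigl(1+\abs{\Gamma_{<n}}\bigr)s_{n,l-1},\qquad
 s_{n,l}=s_{n,l-1}+p_n\,d_{n,l}.
\end{equation}
Then choose $\Gamma_n$ so that
\begin{equation}\label{e:big}
 \abs{\Gamma_n}>s_{n,k-1}.
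\end{equation}

\medskip\noindent\emph{Step 1: the games.}
Let $c$ be given. For $n\in\N$ and $\pi:\Gamma_{<n}\to\set{0,\dots,k}$, the game $G(n,\pi)$ has rounds $l=0,\dots,k-1$. Put $A_{-1}=\emptyset$. In round $l$, Player~I demands a set $D_l\subset\Gamma_{\ge n}$, and Player~II answers with a set $A_l$ such that $A_{l-1}\cup D_l\subset A_l\subset\Gamma_{\ge n}$. The moves must satisfy
\[
 \abs{D_l\cap\Gamma_\nu}\le d_{\nu,l}\quad\text{and}\quad
 \abs{A_l\cap\Gamma_\nu}\le s_{\nu,l}\qquad\text{for all }\nu\ge n .
\]
By~\eqref{e:sizes}, Player~II always has a legal answer. The \emph{outcome} is the point $x\in M_k$ that equals $\pi$ on $\Gamma_{<n}$ and records the entry times on $\Gamma_{\ge n}$:
\begin{equation}\label{e:outcome}
 x(\gamma)=\min\bigl(\set{l:\gamma\in A_l}\cup\set{k}\bigr).
\end{equation}
Player~II wins if $c(x)=n$. The game has finitely many rounds, so one of the players has a winning strategy.

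We claim that Player~II has a winning strategy in at least one of these games. Suppose not, and fix a winning strategy for Player~I in each of them. We play against all these strategies at once, by constructing sets $\emptyset=E_{-1}\subset E_0\subset\dots\subset E_{k-1}\subset\N$ and answering $E_l\cap\Gamma_{\ge n}$ in round $l$ of $G(n,\pi)$. Let $E_l$ be the union of $E_{l-1}$ and of the demands made in round $l$ of all the games. Only the $p_\nu$ games with $n\le\nu$ make demands in $\Gamma_\nu$. By induction on $l$,
\[
 \abs{E_l\cap\Gamma_\nu}\le s_{\nu,l-1}+p_\nu\,d_{\nu,l}=s_{\nu,l},
\]
so all the answers are legal. Define $x$ on all of $\N$ by~\eqref{e:outcome}, with $E_l$ in place of $A_l$. Let $n=c(x)$, and let $\pi$ be the restriction of $x$ to $\Gamma_{<n}$. Then $x$ is the outcome of our play of $G(n,\pi)$, and we have won it. This contradiction proves the claim.

\medskip\noindent\emph{Step 2: a family of plays.}
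Fix $n$, $\pi$ and a winning strategy for Player~II in $G(n,\pi)$. We run simultaneously one play against this strategy for each pair $(\sigma,j)\in\Gamma_n\times\set{0,\dots,m}$, and denote its answers by $A_l^{\sigma,j}$.

For $1\le j\le m$, call $j-1$ and $j$ \emph{partners in round $l$} if $l\in L_j$. Since $L_j\cap L_{j+1}=\emptyset$, an index has at most one partner in each round. The demand in round $l$ of the play $(\sigma,j)$ is the union of the following sets:
\begin{itemize}
\item the set $H_l=\Gamma_{>n}\cap\bigcup_{\tau\in\Gamma_n}\bigcup_{i=0}^m A_{l-1}^{\tau,i}$, which is the same in all the plays;
\item the set $\Gamma_n\cap A_{l-1}^{\sigma,j'}$, if $j$ has a partner $j'$ in round $l$;
\item the set $\set{\sigma}$, if $l=0$ and $j=0$.
\end{itemize}
This demand has at most $1+s_{n,l-1}\le d_{n,l}$ elements in $\Gamma_n$. For $\nu>n$ it has at most $(m+1)\abs{\Gamma_n}s_{\nu,l-1}\le d_{\nu,l}$ elements in $\Gamma_\nu$. It is therefore legal.

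Let $x_j^\sigma$ be the outcome of the play $(\sigma,j)$. We check (a)--(c) for $x_0^\sigma,\dots,x_m^\sigma$, where $\sigma$ is arbitrary. Condition (a) holds because the strategy is winning.

All outcomes agree on $\Gamma_{<n}$. If $\gamma\in\Gamma_{>n}$ has entry time $l<k-1$ in one play, then $\gamma\in H_{l+1}$, so its entry time is at most $l+1$ in every play. This last bound is trivial when $l\ge k-1$, and (b) follows.

Now let $\gamma\in\Gamma_n$ and $1\le j\le m$, and let $s\le t$ be the two numbers $x_{j-1}^\sigma(\gamma)$ and $x_j^\sigma(\gamma)$. Suppose that some $l\in L_j$ satisfies $s<l<t$. Then $j-1$ and $j$ are partners in round $l$, and $\gamma$ belongs to the previous answer in one of the two plays. Hence it is demanded in round $l$ of the other, which gives $t\le l$, a contradiction. Thus $L_j\cap[s,t)\subset\set{s}$, and (c) follows.

\medskip\noindent\emph{Step 3: the choice of $\sigma$.}
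We show by induction on $l$ that
\begin{equation}\label{e:cone}
 \text{if } 1\le j\le m \text{ and } 0\le l<ja,\text{ then } A_l^{\sigma,j}\text{ does not depend on }\sigma .
\end{equation}
The strategy is fixed, so it suffices to show that the corresponding demands do not depend on $\sigma$. In round $0$ they are empty. Let $1\le l<ja$. The set $H_l$ does not depend on $\sigma$, so we only have to examine $A_{l-1}^{\sigma,j'}$, where $j'$ is the partner of $j$, if there is one. If $j'=j+1$, then $l-1<j'a$. If $j'=j-1$, then $l\in L_j$. Since $L_j$ misses the interval $[(j-1)a,ja)$, we get $l<(j-1)a$, and hence $j'\ge1$ and $l-1<j'a$. In both cases the induction hypothesis applies to $A_{l-1}^{\sigma,j'}$. This proves~\eqref{e:cone}.

In particular, the last answer $A=A_{k-1}^{\sigma,m}$ is the same for all $\sigma$. It has at most $s_{n,k-1}$ elements in $\Gamma_n$, so by~\eqref{e:big} we can pick $\sigma\in\Gamma_n\setminus A$. Then $x_m^\sigma(\sigma)=k$, while $x_0^\sigma(\sigma)=0$ because $\sigma$ was demanded in round $0$ of the play $(\sigma,0)$. The points $x_j=x_j^\sigma$ therefore also satisfy (d).
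\end{proof}

\begin{rem}
The tolerance in (b) cannot be removed. Choose a representative in each class of $M_k$ modulo finite changes, and let $c(x)$ be the least $n$ such that $x$ agrees with its representative on $\Gamma_{\ge n}$. Then two points of colour $n$ that agree outside $\Gamma_n$ are equal. This tolerance is the source of the last term in the next inequality.
\end{rem}

\begin{prop}\label{p:ineq}
Let $X$ be a Banach space that does not contain $\ell_1$. Let $m\ge2$ be even, $a\ge1$ and $k=ma$. Then every map $f:M_k\to X$ satisfies
\begin{equation}\label{e:main}
 \rho_f(k)\le 2\,\omega_f(a)+m\,\omega_f(2).
\end{equation}
\end{prop}

\begin{proof}
We may assume that the right-hand side is finite. Let $(\lambda^{n,0},\lambda^{n,1})_{n\in\N}$ enumerate all pairs of finitely supported rational probability vectors on $\N$ with disjoint supports. Let $(\Gamma_n)$ be the partition given by Lemma~\ref{l:path}. For $i\in\N$ define $T_i:M_k\to M_k$ by setting, for $\gamma\in\Gamma_n$,
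\[
 (T_ix)(\gamma)=
 \begin{cases}
 \varphi_0(x(\gamma))&\text{if } i\in\supp\lambda^{n,0},\\
 \varphi_1(x(\gamma))&\text{otherwise.}
 \end{cases}
\]
Thus, for $e\in\set{0,1}$ and $i\in\supp\lambda^{n,e}$, the map $T_i$ acts on the block $\Gamma_n$ through $\varphi_e$. Put
\[
 F^n_e(x)=\sum_i\lambda_i^{n,e}f(T_ix).
\]
By~\eqref{e:stairs} we have $\norm{T_ix-x}\le a$, and therefore
\begin{equation}\label{e:ends}
 \norm{F_e^n(x)-f(x)}\le\omega_f(a).
\end{equation}

Fix $\varepsilon>0$. We claim that for each $x\in M_k$ there is $n$ such that
\begin{equation}\label{e:dep}
 \norm{F_0^n(x)-F_1^n(x)}<\varepsilon .
\end{equation}
Otherwise, splitting the coefficients into their positive and negative parts, we obtain
\[
 \Bigl\Vert\sum_it_if(T_ix)\Bigr\Vert\ge\frac\varepsilon2\sum_i\abs{t_i}
\]
for all finitely supported rational sequences $(t_i)$ with sum zero. The bounded sequence $\bigl(f(T_ix)-f(T_1x)\bigr)_{i\ge2}$ is then equivalent to the unit vector basis of $\ell_1$, contrary to the hypothesis.

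Let $c(x)$ be the least $n$ satisfying~\eqref{e:dep}, and take $n$ and $x_0,\dots,x_m$ from Lemma~\ref{l:path}. For an integer $j$, write $F_j=F^n_e$, where $e\in\set{0,1}$ has the parity of $j$. Let $1\le j\le m$ and $i\in\supp\lambda^{n,e}$. The points $T_ix_j$ and $T_ix_{j-1}$ differ by at most $2$ on $\Gamma_n$, by (c). They also differ by at most $2$ outside $\Gamma_n$, by (b) and~\eqref{e:stairs}. Averaging over $i$ gives
\begin{equation}\label{e:link}
 \norm{F_j(x_j)-F_j(x_{j-1})}\le\omega_f(2).
\end{equation}
By (a) and~\eqref{e:dep}, we also have $\norm{F_j(x_j)-F_{j+1}(x_j)}<\varepsilon$. Apply these two estimates and~\eqref{e:ends} along the chain
\[
 f(x_0),\ F_1(x_0),\ F_1(x_1),\ F_2(x_1),\ F_2(x_2),\ \dots,\ F_m(x_{m-1}),\ F_m(x_m),\ f(x_m).
\]
We get
\[
 \norm{f(x_0)-f(x_m)}\le2\,\omega_f(a)+m\,\omega_f(2)+(m-1)\varepsilon .
\]
Since $\norm{x_0-x_m}=k$ and $\varepsilon$ is arbitrary, \eqref{e:main} follows.
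\end{proof}

\begin{thm}\label{t:Main}
Let $X$ be a Banach space that does not contain $\ell_1$.
\begin{enumerate}
\item[(i)] Every uniformly continuous map $f:B_{\ell_\infty}\to X$ satisfies $\rho_f(2)=0$. In particular, $B_{\ell_\infty}$ does not embed uniformly into $X$.
\item[(ii)] Every map $f:\ell_\infty\to X$ satisfies $\rho_f(t)\le4(\sqrt t+2)\,\omega_f(1)$ for all $t>0$. In particular, $\ell_\infty$ does not embed coarse Lipschitz into $X$.
\item[(iii)] For even $m$, every bi-Lipschitz embedding of $M_{m^2}$ into $X$ has distortion at least $m/4$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $\mathbf 1$ be the constant sequence. Applying Proposition~\ref{p:ineq} to the map $x\mapsto f\bigl(\frac2kx-\mathbf 1\bigr)$ on $M_k$ gives
\[
 \rho_f(2)\le2\,\omega_f\Bigl(\frac2m\Bigr)+m\,\omega_f\Bigl(\frac4{ma}\Bigr).
\]
Let first $a\to\infty$ and then $m\to\infty$.

(ii) We have $\omega_f(r)\le r\,\omega_f(1)$ for all positive integers $r$. Choose an even $m$ with $\sqrt t\le m\le\sqrt t+2$, and apply Proposition~\ref{p:ineq} with $a=m$ to the restriction of $f$ to $M_{m^2}$. This gives $\rho_f(t)\le\rho_f(m^2)\le4m\,\omega_f(1)$.

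(iii) If $\norm{x-y}\le\norm{f(x)-f(y)}\le D\norm{x-y}$ on $M_{m^2}$, then~\eqref{e:main} with $a=m$ yields $m^2\le4Dm$.
\end{proof}

\begin{cor}\label{c:Asplund}
No Asplund space contains a uniformly homeomorphic copy of $B_{\ell_\infty}$ or a coarse Lipschitz copy of $\ell_\infty$. In particular, a compact space $K$ for which $C(K)$ contains such a copy is not scattered. \qed
\end{cor}

\begin{cor}\label{c:c0}
For every set $\Gamma$, the space $\ell_\infty$ embeds neither uniformly nor coarsely into $c_0(\Gamma)$. Moreover, $B_{\ell_\infty}$ fails the uniform Stone property.
\end{cor}

\begin{proof}
The uniform case is contained in Corollary~\ref{c:Asplund}. The last assertion follows from it by Pelant's characterization~\cite{Pelant}, recalled in the Introduction.

The coarse case reduces to the uniform one, as is known in general~\cite{Swift}; here is the short argument. Let $f:\ell_\infty\to c_0(\Gamma)$ be a coarse embedding, and let $Z\subset\ell_\infty$ be the set of integer-valued sequences. Two points of $Z$ at distance $r$ are joined by $r$ steps of length $1$ inside $Z$, so $f|_Z$ is Lipschitz. Extend it coordinatewise to a Lipschitz map from $\ell_\infty$ into $\ell_\infty(\Gamma)$, and compose with Lindenstrauss's $2$-Lipschitz retraction~\cite{Lindenstrauss}
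\[
 y\longmapsto\sign(y)\bigl(\abs y-\dist(y,c_0(\Gamma))\bigr)^+
\]
onto $c_0(\Gamma)$. We obtain a Lipschitz map $g:\ell_\infty\to c_0(\Gamma)$ that agrees with $f$ on $Z$. Every point of $\ell_\infty$ lies within $1/2$ of $Z$, so $\rho_g(t)\to\infty$. But Theorem~\ref{t:Main}(i), applied to $x\mapsto g(Rx)$, gives $\rho_g(2R)=0$ for every $R>0$.
\end{proof}

\section{Appendix}
The finiteness of the blocks served only to keep the index set countable. With larger blocks we can handle more colours.

\begin{thm}\label{t:kappa}
For every infinite cardinal $\kappa$ there is a set $\Gamma$ such that Proposition~\ref{p:ineq} and Theorem~\ref{t:Main} hold for all Banach spaces $X$ not containing $\ell_1(\kappa)$, with $\set{0,\dots,k}^\Gamma$ in place of $M_k$ and $\ell_\infty(\Gamma)$ in place of $\ell_\infty$.
\end{thm}

\begin{proof}
Fix $m$ and $a$. Define pairwise disjoint blocks $\Gamma_n$, now indexed by the ordinals $n<\kappa$, by transfinite recursion. The definition of $p_n$ and the formulas~\eqref{e:sizes} and~\eqref{e:big} are unchanged, and are read in cardinal arithmetic. Let $\Gamma^{m,a}$ be the union of the blocks. The games still have $k$ rounds, so they are determined. Apart from this, the proof of Lemma~\ref{l:path} used only~\eqref{e:big} and the fact that a union of $p$ sets of size at most $d$ has size at most $pd$. Hence the lemma holds for colourings $c:\set{0,\dots,k}^{\Gamma^{m,a}}\to\kappa$.

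There are exactly $\kappa$ pairs of finitely supported rational probability vectors on $\kappa$ with disjoint supports. Enumerate them by $n<\kappa$, and define $T_i$ for $i<\kappa$ as before. If~\eqref{e:dep} fails for some $x$ and all $n$, then the family $\bigl(f(T_ix)-f(T_0x)\bigr)_{0<i<\kappa}$ is equivalent to the unit vector basis of $\ell_1(\kappa)$. The remainder of the proof of Proposition~\ref{p:ineq} is unchanged.

Finally, take a set $\Gamma$ containing a copy of each of the countably many sets $\Gamma^{m,a}$. Extension by zero embeds $\set{0,\dots,k}^{\Gamma^{m,a}}$ isometrically into $\set{0,\dots,k}^{\Gamma}$. So~\eqref{e:main} holds on the latter space for all $m$ and $a$, and Theorem~\ref{t:Main} follows from it as before.
\end{proof}

This determines which isomorphism-invariant classes of Banach spaces receive all bounded uniformly discrete metric spaces with bounded distortion.

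\begin{cor}
Let $\mathcal C$ be a class of Banach spaces that is closed under isomorphisms. The following are equivalent.
\begin{enumerate}
\item[(i)] There is $D<\infty$ such that every bounded uniformly discrete metric space embeds with distortion at most $D$ into a member of $\mathcal C$.
\item[(ii)] Every bounded uniformly discrete metric space embeds isometrically into a member of $\mathcal C$.
\item[(iii)] For every infinite cardinal $\kappa$, some member of $\mathcal C$ contains $\ell_1(\kappa)$.
\end{enumerate}
\end{cor}

\begin{proof}
Clearly (ii) implies (i). Assume (i), fix $\kappa$, and let $\Gamma$ be given by Theorem~\ref{t:kappa}. Choose an even $m>4D$. A space into which $\set{0,\dots,m^2}^\Gamma$ embeds with distortion at most $D$ must contain $\ell_1(\kappa)$, and (iii) follows.

For (iii)$\Rightarrow$(ii) we use Lipschitz-free spaces, as in~\cite{PS}. A bounded uniformly discrete space $U$ is bi-Lipschitz equivalent to an equilateral one. Its free space $\mathcal F(U)$, which contains $U$ isometrically, is therefore isomorphic to $\ell_1(\Lambda)$ for some set $\Lambda$. By (iii), $\mathcal F(U)$ is isomorphic to a subspace of some $X\in\mathcal C$. An equivalent norm on a subspace extends to an equivalent norm on $X$, so a renorming of $X$ contains $U$ isometrically.
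\end{proof}

We close by noting the limits of Theorem~\ref{t:Main}. By Aharoni's theorem, $\ell_\infty$ cannot be replaced in it by any separable space. Nor can $\ell_1$ be replaced by a space that fails the Schur property, such as $c_0$ or an infinite-dimensional reflexive space. Indeed, let $\theta(t)=\max(t,\sqrt t)$. Kalton~\cite{Kalton04} proved that the Lipschitz-free space over $(M,\theta\circ d)$ has the Schur property for every metric space $(M,d)$. For $M=\ell_\infty$, the canonical map into this free space is both a uniform and a coarse Lipschitz embedding.

\end{document}
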